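\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Irrational moduli spaces of hyperelliptic curves]
{Rationally connected moduli spaces of marked hyperelliptic curves that are not rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_{g,n}$ be the moduli space of smooth complex hyperelliptic curves of genus $g$ with $n$ marked points. It is known to be rational for $n\leqslant 3g+6$, and it is uniruled exactly when $n\leqslant 4g+5$. We show that for every $g\geqslant 50$ the space $H_{g,4g+5}$ is rationally connected but not rational, and not even ruled. More precisely, every fibration of this space with uniruled fibers factors through its natural map to $M_{0,4g+5}$. We also determine its group of birational automorphisms.
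\end{abstract}

\maketitle

\section{Introduction}

Write $M_{g,n}$ for the moduli space of smooth complex curves of genus $g$ with $n$ marked points and, for $g\geqslant2$, write $H_{g,n}\subset M_{g,n}$ for the hyperelliptic locus. Florence, Hoffmann and Reichstein~\cite{fhr} proved that all twisted forms of $\overline M_{g,n}$ are stably rational for many small $g$ and $n$. Behind their work lies the classical problem of deciding which moduli spaces of marked curves are rational. As far as we know, every space $M_{g,n}$ or $H_{g,n}$ that has been proved irrational over $\bbC$ fails to be rationally connected. Our aim is to show that rationality can also fail within the rationally connected range.

Here is what was known in the hyperelliptic case.

\begin{thm}\label{thm.known}
Let $g\geqslant 2$. The space $H_{g,n}$ is

\smallskip
(a) rational for $n\leqslant 3g+6$ {\rm(Casnati~\cite{casnati}, Canning--Larson~\cite{cl})},

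\smallskip
(b) uniruled for $n\leqslant 4g+5$ {\rm(Benzo~\cite{benzo}, Agostini--Barros~\cite{ab})},

\smallskip
(c) of Kodaira dimension $4g+3$ for $n=4g+6$, and of general type for $n\geqslant 4g+7$ {\rm(Schwarz~\cite{schwarz}, Barros--Mullane~\cite{bm})}.
\end{thm}

Taking the images of the marked points under the hyperelliptic map defines a rational map $\pi\colon H_{g,n}\dashrightarrow M_{0,n}$. We prove the following.

\begin{thm}\label{thm.main}
Let $g\geqslant 50$ and $n=4g+5$.

\smallskip
(a) $H_{g,n}$ is rationally connected but not rational. It is not birational to $T\times\bbP^1$ for any variety $T$.

\smallskip
(b) Every dominant rational map $H_{g,n}\dashrightarrow T$ whose general fiber is irreducible and uniruled factors through $\pi$.

\smallskip
(c) The group of birational automorphisms of $H_{g,n}$ is $(\bbZ/2)^{n-1}\rtimes \operatorname{S}_n$. It acts by permuting the marked points and replacing some of them by their conjugates.
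\end{thm}

We add a few comments.

\smallskip
(1) By (a), no twisted form of these spaces in characteristic zero is rational. Part (c) is a birational counterpart of the Fantechi--Massarenti theorem on which~\cite{fhr} is based.

\smallskip
(2) We use the Noether--Fano method~\cite{pukh-book}. The closest results are Pukhlikov's theorems on fibrations in Fano complete intersections~\cite{pukh-fibre}. They require the codimension to be small compared with the dimension, and all fibers to satisfy conditions of general position. The general fiber of $\pi$ is a special intersection of $2g+2$ quadrics in $\bbP^{4g+4}$. It contains linear spaces of half its dimension, and it becomes reducible along divisors of the base.

\smallskip
(3) We bound the average order of vanishing of sections from above by a Wronskian, and from below by differentiating along the moduli space. The first device goes back to H.~Cartan's second main theorem. The second is inspired by Ein--K\"uchle--Lazarsfeld~\cite{ekl} and Voisin~\cite{voisin}. The averages themselves are a version of Chow weights~\cite{mumford,ef}; their connection with movable linear systems appears in~\cite{sz}. Cutting by tangent hyperplanes is Pukhlikov's technique.

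\smallskip
(4) The bound $50$ is not optimized. The proof does not reach $g=2$, so it produces no irrational $M_{g,n}$. We do not decide whether the spaces in Theorem~\ref{thm.main} are unirational or stably rational.

\smallskip
Section~\ref{sect.strategy} reduces Theorem~\ref{thm.main} to four lemmas, which are proved in Sections~\ref{sect.wronskian}--\ref{sect.vertical}.

\section{Preliminaries}

Throughout, $m=2g+2\geqslant102$, $n=2m+1$ and $K=\bbC(M_{0,n})$. We write $t_+=\max(t,0)$.

\subsection{A Fano fibration}

Let $x_1,\dots,x_n\in\bbP^1(K)$ be the tautological points. We call them \emph{marks} and represent them by vectors $\mathbf x_i\in K^2$. Let $f$ be the binary form of degree $m$ with indeterminate coefficients $f_0,\dots,f_m$. Its zeros $w_1,\dots,w_m$ will be called \emph{roots}. Put
\[ R=K[f_0,\dots,f_m,y_1,\dots,y_n]/(y_i^2-f(\mathbf x_i)),\qquad X=\operatorname{Proj}R,\]
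where $\deg f_j=2$ and $\deg y_i=1$. A general point of $X$ gives the curve $y^2=f(x)$ with the points $(x_i,y_i)$. Thus the function field $L$ of $X$ is $\bbC(H_{g,n})$, and $X$ is a model of the generic fiber of $\pi$.

Define $X_{m',n'}$ in the same way, using forms of degree $m'$ and $n'>m'$ of the marks. The hyperplanes $f(x_i)=0$ are in general position. Hence $X_{m',n'}$ is a smooth complete intersection of quadrics of dimension $m'$ in $\bbP^{n'-1}$. It is a Galois cover of $\bbP^{m'}$ whose group $G$ is generated by any $n'-1$ of the sign changes $\iota_i\colon y_i\mapsto-y_i$. Let $H$ be the hyperplane class; then $K_X=-H$.

For a subvariety $Y\subset X_{m',n'}$ set $\delta(Y)=\deg Y/\deg X_{m',n'}$. By the Lefschetz theorem, \emph{$\delta(Y)$ is an integer if $m'>2\operatorname{codim}Y$}.

Prescribing a root $u$ cuts out a smooth divisor of $X_{m',n'}$. If $u$ is not a mark, it has class $2H$ and is geometrically $X_{m'-1,n'}$. If $u=x_i$, it is $H_i=\{y_i=0\}\simeq X_{m'-1,n'-1}$. In particular,
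\[ Z_i=\{y_i=f'(x_i)=0\}\subset X \]
is geometrically $X_{m-2,n-1}$, and $\delta(Z_i)=2$.

We write $\Delta$ both for the discriminant of $f$ and for its divisor on $X$. This divisor is reduced and irreducible, of class $4(m-1)H$. Its normalization is $X_{m-2,n}\times\bbP^1$, via
\begin{equation}\label{e.norm}
f=q^2f^*,\qquad y_i=q(x_i)y_i^*,\qquad \deg q=1 .
\end{equation}

\subsection{Vector fields}

Choose an affine coordinate $x$ in which three marks are constant. We describe $\bbC$-derivations of $R$ as if all marks could move. It is understood that one then subtracts the infinitesimal M\"obius transformation which restores the three constant marks.

\smallskip
$\bullet$ $\xi_i$ moves the $i$-th point along the curve: $\xi_ix_i=y_i$ and $\xi_iy_i=f'(x_i)/2$, while $f$ and the other $x_l,y_l$ are fixed. It has degree $1$.

\smallskip
$\bullet$ $\theta_j$ is a Schiffer variation at $z=x_j$. Fix an index $o\neq j$ and put
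\[ \theta_ju=\frac{f(z)}{u-z},\qquad \theta_jz=-f'(z)+\frac{(m-3)f(z)}{z-x_o},\]
where $u$ is any root, or any mark other than $z$. Then $\theta_jf=(f(x)f'(z)-f'(x)f(z))/(x-z)$, and $\theta_j(f(x_l))$ is divisible by $f(x_l)$ for every $l$. So $\theta_j$ is a derivation of $R$ of degree $2$.

\smallskip
$\bullet$ Let $I$ be a set of $m+1$ indices, $I^c$ its complement, and $y_I=\prod_{i\in I}y_i$. Then $\zeta_I$ is the $K$-linear derivation with $\zeta_If=y_I\prod_{j\in I^c}(x-x_j)$. It has degree $m-1$.

\smallskip
The $\xi_i$ and $\theta_j$ are tangent to $\Delta$. The $\zeta_I$ span the tangent space of $X$ at every point. Indeed, any $m+1$ of the $y_j$ that include all the vanishing ones are local coordinates on the cone, and each coordinate field is a unit times some $\zeta_I$.

Modulo multiples of the Euler derivation, these fields transform under changes of coordinate as $\mathrm{SL}_2$-invariant expressions that are homogeneous in the $\mathbf x_l$. The field $\xi_i$ has degree $m/2-2$ in $\mathbf x_i$, and $\theta_j$ has degree $m-4$ in $\mathbf x_j$; both have degree $0$ in the other vectors. The field $\zeta_I$ has degree $m/2$ in $\mathbf x_l$ for $l\in I$ and degree $1$ for $l\in I^c$. To check this for $\theta_j$, pass to the coordinate $1/(x_o-x)$, which is determined by $x_o$ up to an affine map. Modulo a M\"obius field, $(x_o-z)^{4-m}\theta_j$ is given in this coordinate by the same formulas without the last term.

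\begin{lem}\label{lem.geometry}
(a) Suppose that the form $f$ at a point $P\in X$ has roots of multiplicities $m_j$, and let $\kappa=\sum\lfloor m_j/2\rfloor$. The base locus of the hyperplanes tangent to $X$ at $P$ is a cone with vertex $P$ of dimension at most $\kappa$.

\smallskip
(b) Let $m'\geqslant5$, and let $Y\subset X_{m',n'}$ be irreducible of codimension at most $2$ and contained in no $H_l$. If $\xi_i$ is tangent to $Y$, then $\iota_iY=Y$.

\smallskip
(c) Let $m'\geqslant5$. Over $\overline K$, a prime divisor $D\subset X_{m',n'}$ has multiplicity at most $2\delta(D)$ along every subvariety of codimension $2$.
\end{lem}

\begin{proof}
(a) As $X$ is cut out by quadrics, the base locus consists of $P$ and the lines through $P$. Along such a line the form is $f+2tg_1+t^2g_2$, and $g_1^2-fg_2$ vanishes at all $2m+1$ marks. So $fg_2$ is a square, and $g_2$ is a fixed form times the square of a form of degree $\kappa$.

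(b) The image $Y_0$ of $Y$ in $\bbP^{m'}$ does not depend on $x_i$, and its general form has a simple root that moves. So the hyperplane $f(x_i)=0$ meets $Y_0$ transversally at a point lying on no other branch hyperplane. The local monodromy there is $\iota_i$.

(c) Let $D=\{s=0\}$, let $e=\delta(D)$, and let $\mu$ be the multiplicity. If some $\xi_i$ is not tangent to $D$, B\'ezout's theorem for $s$ and $\xi_is$ gives $\mu(\mu-1)\leqslant e(e+1)$, so $\mu\leqslant e+1$. Otherwise $D$ is not an $H_l$, and by (b) it is pulled back from a hypersurface of degree $e/2$ in $\bbP^{m'}$. Pulling back at most doubles multiplicities.
\end{proof}

\subsection{Places and clusters}

A \emph{place} is a divisorial valuation $v$ of $L$ with value group $\bbZ$; we extend it to $\overline L$. It is \emph{horizontal} if it is trivial on $K$, and \emph{vertical} otherwise. It is \emph{ordinary} if it is the order along the preimage of a prime divisor of $M_{0,n}$. A \emph{system of places} is either

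\smallskip
(H) one horizontal place, with weight $\gamma_v=1$, or

\smallskip
(V) a set of vertical places, all but finitely many of them ordinary, with weights $\gamma_v\geqslant0$ such that $\sum\gamma_vv(\phi)=0$ for all $\phi\in K^*$.

\smallskip
For each $v$ choose an \emph{adapted coordinate} $x$. This means that three marks are complex constants, all marks and roots are $v$-integral, and no residue class contains more than $m$ marks. To find one, take a vertex of the tree spanned by the marks at which no branch carries more than half of them. Then send three marks in different branches to general complex numbers. We use the same coordinate for almost all places of a system.

For the purpose of computing valuations, scale the matrix of this change of coordinates to have determinant $1$. Let $f_v$ be the new leading coefficient of $f$, and $x_{i,v}$ the new second component of $\mathbf x_i$. For $s\in R_e$ set
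\[ v(s)=\tfrac12v(s^2/f_v^e),\qquad \nu(s)=\sum_v\gamma_vv(s),\qquad \ell_i=-\sum_v\gamma_vv(x_{i,v}).\]
Let $Q$ be an invariant expression of degree $b_i$ in $\mathbf x_i$. Write $\bar v(Q)$ for its valuation in the adapted coordinate, with $f$ monic and $\mathbf x_i=(x_i,1)$. Then $\nu(Q)=\sum\gamma_v\bar v(Q)-\sum b_i\ell_i$.

For $t>0$, the relation $v(u-u')\geqslant t$ partitions the set of marks and roots. A class with at least two elements is a \emph{cluster}. Let $k\leqslant m$ be the number of its roots and $r\leqslant m$ the number of its marks. Let $r_I$ count the marks with index in $I$, and let $1_i=r_{\{i\}}$. For a function $F$ on clusters put
\[ \int_vF=\int_0^\infty\Big(\sum_{\text{clusters at level }t}F\Big)\,dt,\qquad \int F=\sum_v\gamma_v\int_vF .\]
Write $\ell_I=\sum_{i\in I}\ell_i$ and $\ell=\ell_1+\dots+\ell_n$. The product formula for $\det(\mathbf x_i,\mathbf x_j)$ gives $\ell_i+\ell_j=\int1_i1_j$ for $i\neq j$. We obtain
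\begin{equation}\label{e.clusters}
\begin{aligned}
v(\Delta)&=\int_vk(k-1), &\qquad \nu(y_i)&=\frac12\int k1_i-\frac m2\ell_i,\\
4m\ell&=\int r(r-1), & 2(|I|-1)\ell_I&=\int r_I(r_I-1).
\end{aligned}
\end{equation}
In particular, $\ell_I\geqslant0$ when $|I|\geqslant2$. We number the marks so that $\ell_1\leqslant\dots\leqslant\ell_n$. Then
\begin{equation}\label{e.light}
|\ell_1|\leqslant\ell_2\leqslant\ell/(2m-1).
\end{equation}
In case (H), every $\ell_i$ is $0$ and every cluster has $r\leqslant1$.

\subsection{Differential forms}

We extend $v$ to differential forms, absolute or relative to $K$, using the lattice spanned by wedge products of forms $d\log\phi$. This is compatible with finite field extensions. For an absolute form of top degree, the value is the order of vanishing plus $1$.

Let $\omega_0=\bigwedge dx_l$, taken over the non-constant marks, and let
\[ \Omega=\Delta^{1/2}\,dw_1\wedge\dots\wedge dw_m/(y_1\cdots y_n), \]
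a nowhere vanishing section of $K_X+H$. These expressions have degrees $2$ and $-m/2$ in each $\mathbf x_i$. Put
\[ A_0=\bar v(\omega_0),\qquad A=\bar v(\omega_0\wedge\Omega)=A_0+\bar v(\Omega).\]
For a horizontal place, $A_0=0$ and $A$ is the log discrepancy over $X$. For a vertical place, $A_0$ is a positive integer.

Order each residue class, marks first, starting with the constant mark if there is one. For each element $u$ other than the first, choose a nearest predecessor $u^-$. Let $\bar u$ be the first mark of the class, or the mean of its elements if it has no mark. The forms $d\log(u-u^-)$ and the non-zero $d\bar u$ are integral and form a basis, which we call the \emph{tree basis}.

Let $B\geqslant0$ be the value of its wedge product. Then $B=B_0+B_X$, where $B_0\geqslant0$ comes from the marks and $B_X\geqslant0$ from the roots (taken relative to $K$). The sum of $v(u-u^-)$ is $\int_v(r-1)_+$ over the marks, and $\int_v(k+r-1)$ over all $u$. Hence
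\begin{equation}\label{e.A}
A_0=B_0+\int_v(r-1)_+,\qquad A=B+\int_v\alpha(k,r),
\end{equation}
where $\alpha(k,r)=\frac{k(k+1)}2-\frac{kr}2+r-1$. Set $\cA=\nu(\Omega)$. By~\eqref{e.clusters},
\begin{equation}\label{e.calA}
\cA=\sum\gamma_vB_X+\int\big(a(k,r)-1_{r=0}\big),
\end{equation}
where
\begin{equation}\label{e.a}
a(k,r)=\frac{k(k+1)}2-\frac{kr}2+\frac{r(r-1)}8=\frac{(2k-r)(2k-r+1)}8+\frac k4 .
\end{equation}

For a field $\partial$ written in the adapted coordinate, let $\beta_v(\partial)$ be the least number such that $v(\partial s)\geqslant v(s)-\beta_v(\partial)$ for all homogeneous $s$. Let $\cX$ be the family defined by $y_i^2=f(x_i)$ over the affine space of the non-constant marks.

\begin{lem}\label{lem.drop}
(a) We have
\begin{gather*}
\beta_v(\xi_i)\leqslant B+\int_v(1-\tfrac k2)1_i,\qquad \beta_v(\theta_j)\leqslant B+\int_v(2-k)1_j,\\
\beta_v(\zeta_I)\leqslant B_X+\int_v\big((k-r_{I^c})_+-\tfrac12kr_I\big).
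\end{gather*}

(b) Let $v$ be horizontal with center $W\subset X$. Suppose that the general form on $W$ has $\dim W+b$ distinct roots that are not marks. Then $B\geqslant b\geqslant 0$, and $B$ can be replaced by $B-(b-1)_+$ in the first two bounds.

\smallskip
(c) Suppose that the center of $v$ on $\cX$ has codimension $c$, and that at its generic point $\partial$ is regular and $\cX$ is smooth over the base. Then $A\geqslant c$ and $\beta_v(\partial)\leqslant A-c+1$.
\end{lem}

\begin{proof}
(a) By the formulas defining $\partial$, the values of the tree basis on $\partial$, and also $\partial\log f_v$, have valuation at least minus the stated integral. For $\theta_j$, note that $\theta_j\log(u-u')$ is a combination of terms $f(z)/((u_1-z)(u_2-z))$. For $\zeta_I$, note that $\zeta_Iw=-y_I\prod_{j\in I^c}(w-x_j)/f'(w)$. The M\"obius corrections obey the same bounds.

By Cramer's rule, the coefficients of any $d\log\phi$ in the tree basis have valuation at least $-B$. For relative forms the bound is $-B_X$. This proves (a).

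(b) The means $\bar u$ of the classes without marks lie in an unramified extension, by Hensel's lemma. Their residues define a subvariety of codimension $b$ in an affine space over $K$. Its local equations $\phi_1,\dots,\phi_b$ satisfy $v(\phi_j(\bar u))\geqslant1$. A unimodular change of basis replaces $b$ of the forms $d\bar u$ by the $d\phi_j$. So $B\geqslant b$, and the numerators in Cramer's rule have value at least $b-1$.

(c) Apply the same argument to the differentials of local coordinates on $\cX$, $c$ of which vanish on the center.
\end{proof}

From now on we \emph{reset} $\beta_v(\partial)$ to $0$ in two cases: if $v$ is ordinary, and if $\partial=\xi_i$ and $v$ is the order along a component of a divisor $x_j=x_l$ of $\cX$. In both cases $\partial$ preserves $v$-integrality and $K$ contains a uniformizer. Put
\begin{gather*}
\beta(\xi_i)=\sum\gamma_v\beta_v(\xi_i)+(\tfrac m2-2)\ell_i,\qquad
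\beta(\theta_j)=\sum\gamma_v\beta_v(\theta_j)+(m-4)\ell_j,\\
\beta_\zeta=\max_I\Big(\sum\gamma_v\beta_v(\zeta_I)+\tfrac m2\ell_I+\ell_{I^c}\Big).
\end{gather*}

\subsection{Heights}

Let $E$ be a subquotient of $R_p$ with basis $e_1,\dots,e_N$. Define
\[ \nu(E)=\sum_v\gamma_v\sup\big(v(s_1)+\dots+v(s_N)\big)\in(-\infty,+\infty], \]
where the $s_i\in R_p$ run over representatives of bases of $E$ with wedge product $e_1\wedge\dots\wedge e_N$. By the product formula this does not depend on the basis. Concatenating bases gives $\nu(E)\geqslant\nu(E')+\nu(E/E')$ for $E'\subset E$.

Let $Y\subset X$ be irreducible of dimension $q$, with homogeneous coordinate ring $R_Y$. For a non-zero homogeneous $s\in R_Y$ put $\nu_Y(s)=\nu(Ks)$. Define
\[ h(Y)=\liminf_{p\to\infty}\frac{(q+1)\,\nu(R_{Y,p})}{p\dim R_{Y,p}} .\]

\begin{lem}\label{lem.cut}
(a) If $0\neq s\in R_{Y,e}$ and $e>0$, then $h(Y)\geqslant\nu_Y(s)/e+\min h(Y')$. Here $Y'$ runs over the components of $\{s=0\}\subset Y$, and the minimum is $0$ if $q=0$.

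\smallskip
(b) $\nu(\zeta_Is)\geqslant\nu(s)-\beta_\zeta$ for homogeneous $s\in R$.

\smallskip
(c) Let $(\partial_1,\partial_2)$ be a pair of the type $(\xi,\xi)$, $(\xi,\theta)$ or $(\theta,\theta)$. Let $(a_1,a_2)$ be minimal, in the product order, such that $\partial_2^{a_2}\partial_1^{a_1}s$ is non-zero on $Y$. Then
\[ \nu_Y(\partial_2^{a_2}\partial_1^{a_1}s)\geqslant\nu(s)-a_1\beta(\partial_1)-a_2\beta(\partial_2).\]
\end{lem}

\begin{proof}
(a) We use induction on $q$, which also shows that $h>-\infty$. We have
\[ \nu(R_{Y,p})\geqslant\nu(R_{Y,p-e})+\nu_Y(s)\dim R_{Y,p-e}+\nu((R_Y/s)_p). \]
This settles $q=0$. For $q>0$, filter $R_Y/s$ by shifted quotients of $R$ by homogeneous primes. For any real $h'\leqslant\min h(Y')$, the last term is then at least $h'e\deg(Y)p^q/q!-o(p^q)$. Now sum over $p,p-e,p-2e,\dots$.

(b) This follows from the definitions, as $\zeta_I$ is $K$-linear.

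(c) By minimality, the restriction to $Y$ does not change if Euler multiples are added to the fields. It changes only by the obvious scalar if $s,\partial_1,\partial_2$ are multiplied by elements of $K^*$. So at each place we may compute a lift in the adapted coordinate. Where $\beta_v$ was reset, we first rescale $s$ to have value $0$ in that coordinate.
\end{proof}

\begin{lem}\label{lem.linear}
If $Y$ has dimension $m-2$ or $m-3$, then
\[ h(Y)\geqslant\Lambda:=\int1_{r\geqslant3}\,\frac{k(k-5)}4-0.76\,\ell .\]
\end{lem}

\begin{proof}
Let $\lambda_0,\dots,\lambda_m\in R_2$ be the Taylor coefficients of $f$ at $x_1$. Modulo its predecessors, $\lambda_j$ is an invariant expression of degree $m-2j$ in $\mathbf x_1$.

Fix $v$ and work in the adapted coordinate. Put $M=\int_v1_{r\geqslant3}k$. On linear forms $\lambda$ in the coefficients of $f$ define
\[ v^*(\lambda)=\min\big(v(\lambda(f)),\,v_0(\lambda)+M\big), \]
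where $v_0(\lambda)$ is the least valuation of a coefficient of $\lambda$. Since $v_0\leqslant v^*\leqslant v_0+M$ and the values are discrete, there is an orthogonal basis $\lambda_j'\in\lambda_j+\langle\lambda_0,\dots,\lambda_{j-1}\rangle$. Its values $b_j=v^*(\lambda_j')$ are at most $M$.

For each root $w$, let $z_w$ be a generic point of the smallest closed disc containing $w$ and three marks. Let $z_0$ be a generic point of the unit disc; all these points are taken independent. The values $v(f(z))$ are at most $M$ and have sum $\int_v1_{r\geqslant3}k^2$. The Vandermonde determinant of the $m+1$ points has value $\int_v1_{r\geqslant3}\binom k2$.

Expand evaluation at $z$ in a Taylor series about a mark in the disc. As $z$ is generic, every term has $v^*\geqslant v(f(z))$. So the coefficient of $\lambda_j'$ in evaluation at $z$ has value at least $v(f(z))-b_j$. Taking the determinant gives $\sum b_j\geqslant\int_v1_{r\geqslant3}k(k+1)/2$.

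Put $c_j=\sum_v\gamma_vb_j-(m-2j)\ell_1$. Then
\[ \sum c_j\geqslant\int1_{r\geqslant3}\frac{k(k+1)}2,\qquad c_j\leqslant\int1_{r\geqslant3}k+m|\ell_1| .\]
Apply Lemma~\ref{lem.cut}(a) repeatedly, each time with the first $\lambda_j$ that does not vanish on the current subvariety. This shows that $2h(Y)$ is at least a sum of the $c_j$ with at most three terms omitted. Conclude by~\eqref{e.light}.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}: the overall strategy}\label{sect.strategy}

Let $\phi\in L\setminus K$, and let $\cM$ be the pencil of its level sets. It is spanned over $\bbC$ by coprime elements of $R_d$ for some $d>0$. Let $s_1,s_2$ be general members. Given a system of places, put
\[ v(\cM)=\min(v(s_1),v(s_2)),\qquad \eta=\frac1d\sum\gamma_vv(\cM),\]
\[ N(0)=\eta,\qquad N(\xi_i)=\eta-\beta(\xi_i),\qquad N(\theta_j)=\eta-\tfrac12\beta(\theta_j).\]

\begin{lem}\label{lem.wronskian}
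$h(X)\leqslant2\cA+\frac14\nu(\Delta)$.
\end{lem}

Applying Lemma~\ref{lem.cut}(a) twice, we find an irreducible component $Y$ of $\{s_1=s_2=0\}$ with
\begin{equation}\label{e.key}
h(Y)\leqslant2(\cA-\eta)+\tfrac14\nu(\Delta).
\end{equation}
For horizontal places this remains true, with the same proof, after a finite extension of $K$. The next lemma provides lower bounds for $h(Y)$.

\begin{lem}\label{lem.components}
Every component $Y$ of $\{s_1=s_2=0\}$ is of one of the following types.

\smallskip
(A) For some $p\geqslant1$ there is a non-zero $s'\in R_Y$, of degree between $pd$ and $2pd$, with $\nu_Y(s')\geqslant pdN$. Here $N$ is a convex combination of $N(0)$, $N(\theta_1)$, $N(\theta_2)$, $N(\xi_i)$, $N(\xi_j)$ for some $i\neq j$, and the last two coefficients are each at most $1/2$.

\smallskip
(B) There is a non-zero $s'\in R_Y$, of degree between $d$ and $5d/3$, with $\nu_Y(s')\geqslant d(\eta-\mu\beta_\zeta)$ for some $0\leqslant\mu\leqslant1/(2m-4)$.

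\smallskip
(C) $Y=Z_i$ for some $i$. Put $\rho=\frac{m-1}{m+1}$. There are $0\leqslant\mu\leqslant1/2$ and sets $I,J$ with $|I|=m+1$ and $|J|=n-2$ such that
\[ \frac{h(Y)}\rho\geqslant\eta-\mu\beta_\zeta+\mu_1\nu(y_I)+\mu_2\nu(y_J), \]
where $\mu_1=\frac{m(1-2\mu)}{2m+2}$ and $\mu_2=\frac{m+2\mu}{4m-2}$.
\end{lem}

Comparing these bounds will give two inequalities.

\begin{lem}\label{lem.horizontal}
In case {\rm(H)}, $\eta\leqslant A-1$. That is, $(X,\frac1d\cM)$ is canonical.
\end{lem}

\begin{lem}\label{lem.vertical}
In case {\rm(V)}, $\eta\leqslant\cA+\cK$, where $\cK=\sum\gamma_v(A_0-1)-2\ell$.
\end{lem}

We now deduce Theorem~\ref{thm.main} from the last two lemmas. Let $V$ be a smooth projective model of $L$ on which $\phi$ is a morphism. Let $C\subset V$ be a member of a covering family of curves, and give each prime divisor $E\subset V$ the weight $E\cdot C\geqslant0$. The vertical divisors then form a system of places.

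Compute the divisor of the rational pluricanonical form $(\omega_0\wedge\Omega)^d/s_1$ and intersect it with $C$. The result is
\[ \Big(K_V+\frac1d\cM\Big)\cdot C=(\cA+\cK-\eta)+\sum_{E\text{ horizontal}}(E\cdot C)\Big(A-1-\frac{v_E(\cM)}d\Big), \]
where the first bracket on the right refers to the vertical system. By Lemmas~\ref{lem.horizontal} and~\ref{lem.vertical}, the right side is non-negative.

Suppose that $\phi$ is pulled back from a variety $T$ as in (b). Then we can take for $C$ a free rational curve in a fiber. It has $\cM\cdot C=0$ and $K_V\cdot C<0$, a contradiction. Hence $\bbC(T)\subset K$, which proves (b).

In particular $\dim T\leqslant\dim H_{g,n}-m$, so $H_{g,n}$ is not ruled. It is rationally connected by~\cite{ghs}, since $M_{0,n}$ is rational and smooth Fano varieties are rationally connected. This proves (a).

By (b), a birational automorphism preserves $K$. By Lemma~\ref{lem.horizontal} and the Noether--Fano inequality~\cite{corti,pukh-book}, it induces a semilinear projective automorphism of $X\subset\bbP^{2m}$. The quadrics through $X$ are
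\[ \sum_i\frac{q(x_i)}{\prod_{j\neq i}(x_i-x_j)}\,y_i^2,\qquad\deg q\leqslant m-1 .\]
The singular ones form $n$ hyperplanes $q(x_i)=0$, whose general members have the coordinate points as vertices. So, after composing with a permutation, the automorphism is diagonal.

These hyperplanes are $n$ points on a unique rational normal curve in the dual $\bbP^{m-1}$, with parameters $x_i$. Thus all cross-ratios are fixed, and the automorphism is $K$-linear. It then acts trivially on $\bbP^{m-1}$, and hence lies in $G$. This proves (c).

\section{Proof of Lemma~\ref{lem.wronskian}}\label{sect.wronskian}

Let $\Gamma_p=\{\epsilon\in\bbZ_{\geqslant0}^m:\sum\lceil\epsilon_j/2\rceil\leqslant p\}$. The series $\sum|\Gamma_p|t^p=(1+t)^m/(1-t)^{m+1}$ is the Hilbert series of $R$. The set $\Gamma_p$ is closed under decreasing coordinates, and it lies between the simplices $|\epsilon|\leqslant2p-m$ and $|\epsilon|\leqslant2p$. Put $N_p=|\Gamma_p|$ and $M_p=\sum_{\Gamma_p}\epsilon_1$. Then $M_p\sim2pN_p/(m+1)$.

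At a point of $X\setminus\Delta$ use the local coordinates $u_j$ given by the displacements of the roots. If $w_j=x_i$ at the point, use $u_j=\sqrt{x_i-w_j}$ instead. For a basis $e_1,\dots,e_{N_p}$ of $R_p$ consider
\[ W=\det(\partial_u^\epsilon e_i)_{\epsilon\in\Gamma_p,\,i}\cdot(du_1\wedge\dots\wedge du_m)^{M_p}.\]
Changing the trivialization of $H$, or reparametrizing each $u_j$ separately, acts on the rows by a triangular matrix. So, up to sign, $W$ is a well defined section of $pN_pH+M_pK_X$ on $X\setminus\Delta$.

We claim that $W$ has no zeros there. Suppose first that no root is a mark. Up to a constant,
\[ y_i=1-\sum_j\frac{u_j}{2(x_i-w_j)}-\sum_j\frac{u_j^2}{8(x_i-w_j)^2}+\sum_{j<l}\frac{u_ju_l}{4(x_i-w_j)(x_i-w_l)}+\cdots .\]
The $2m+1$ functions $1$, $(x-w_j)^{-1}$, $(x-w_j)^{-2}$ are linearly independent on the marks. The mixed coefficients are combinations of the $(x-w_j)^{-1}$. Therefore $R_1$ has a basis whose lowest order terms are $1,u_j,u_j^2$.

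The same holds at a general point of $H_i$, where $w_1=x_i$. There $y_i$ supplies $u_1$, and in the other $2m$ sections the coefficient of $u_1^2$ is a multiple of $(x-x_i)^{-1}$. Taking products, we get a basis of $R_p$ with lowest order terms $u^\epsilon$, $\epsilon\in\Gamma_p$. The claim follows.

Since $\Delta$ is irreducible, comparing degrees gives
\[ W=C\,\Delta^{(pN_p-M_p)/(4m-4)}\,\Omega^{M_p},\qquad C^2\in K^*.\]
The exponent of $\Delta$ is asymptotic to $pN_p/(4m+4)$. Also, $W$ depends only on $e_1\wedge\dots\wedge e_{N_p}$. It therefore suffices to prove that, for every basis,
\begin{equation}\label{e.W}
v(W)\geqslant\sum v(e_i)-O(p^m),
\end{equation}
with no error term if $v$ is ordinary.

At an ordinary place the derivations $\partial/\partial w_j$ do not decrease $v$, and $v(\bigwedge dw_j)=0$. So~\eqref{e.W} is clear.

At any other place, choose $z_1,\dots,z_m\in L$ whose logarithmic differentials are a basis of the relative lattice. One can take units lifting a transcendence basis of the residue extension, together with a uniformizer if $v$ is horizontal. The operators $D_j=z_j\partial/\partial z_j$ do not decrease $v$.

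Express the $\partial_w^\epsilon$ through the monomials in the $D_j$. The resulting matrix is block triangular by order, and its entries have value at least $-O(p)$. On the operators of order at most $2p-m$, its determinant is the Jacobian $\bigwedge d\log z_j/\bigwedge dw_j$ raised to the power $M_p-O(p^m)$. Only $O(p^{m-1})$ rows remain. The Cauchy--Binet formula now gives~\eqref{e.W}. \qed

\section{Proof of Lemma~\ref{lem.components}}\label{sect.components}

We begin with a degree estimate.

\begin{lem}\label{lem.hodge}
Let $Y\not\subset\Delta$ be irreducible of codimension $2$, and suppose that its image in $H_{g,0}$ is a divisor. Then $\delta(Y)\geqslant2$.
\end{lem}

\begin{proof}
Suppose that $\delta(Y)=1$. Let $D_0\subset\bbP^m_\bbC$ be the corresponding $\mathrm{SL}_2$-invariant hypersurface; its degree is at least $2$. Its preimage $D\subset X$ is irreducible by Lemma~\ref{lem.geometry}(b), and $\delta(D)\geqslant4$. All $\xi_i$ are tangent to $D$, and one of them is not tangent to $Y$.

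Let $\widetilde D$ be the functorial resolution of the normalization of $D$, formed on the total space over $M_{0,n}$. Vector fields lift to it~\cite[Corollary 4.7]{gkk}. For divisors on $\widetilde D$ write $(E,E')=2^{-m}E\cdot E'\cdot H^{m-3}$. The Hodge index theorem gives
\begin{equation}\label{e.hodge}
(E,E)\leqslant(E,H)^2/4 .
\end{equation}
Identify $Y$ with its strict transform. A field $\xi_i$ transverse to $Y$ gives a non-zero map $\mathcal O_Y(-Y)\to\mathcal O_Y(H)$. Hence $(Y,Y)\geqslant-(Y,H)=-1$.

Suppose that $\iota_jY\neq Y$. Then $T_j=Y\cap H_j$ has $\delta(T_j)=1$, so it is irreducible. It is not contained in $Z_j$, whose divisors have even $\delta$. So $\xi_jy_j\neq0$ at a general point of $T_j$. Near that point, the flow of $\xi_j$ identifies $D$ with the product of $D\cap H_j$ and a disc, with $\iota_j$ acting by $-1$ on the disc. Thus, above that point, the normalization of $D$ is smooth and is fixed by $\iota_j$. Consequently $Y$ and $\iota_jY$ meet over $T_j$, and $(Y,\iota_jY)\geqslant1$.

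If there were six distinct conjugates $\iota_jY\neq Y$, with sum $S$, then $E=Y+S/3$ would have $(E,H)=3$ and $(E,E)\geqslant-1+4-\frac23$. This contradicts~\eqref{e.hodge}. If $\iota_jY=\iota_lY\neq Y$ and $T_j\neq T_l$, then $E=Y+\iota_jY$ has $(E,H)=2$ and $(E,E)\geqslant2$, again a contradiction. Each $T_j$ lies in at most three of the $H_l$. So at most $15$ of the $\iota_j$ move $Y$.

Project $X$ to $\bbP^m$ by $m+1$ of the coordinates $y_j$, including those $15$ and any that vanish on $Y$. Then $Y$ is the full preimage of a subvariety of degree $1$, so it is defined by two linear forms. If $\iota_jY=Y$, then $y_j$ either lies in their span or does not occur in them. So they involve at most $17$ variables. Hence $D_0$ contains every form that vanishes at $17$ general points, which is absurd.
\end{proof}

Now let $Y$ be a component of $\{s_1=s_2=0\}$.

\medskip
{\bf Case I: $Y\not\subset\Delta$.}
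Let $e\in\{0,1,2\}$ be the codimension of the image of $Y$ in $H_{g,0}$. The $\xi_i$ span the tangent spaces of the fibers of the forgetful map. So they span a subspace of dimension $2-e$ in the normal plane of $Y$. A cotangent vector of $H_{g,0}$ has the form $\sum_w q(w)\,dw/f'(w)$ with $\deg q\leqslant m-4$, and its value on $\theta_j$ is $-q(x_j)$.

We choose fields $\partial_1,\partial_2$ spanning the normal plane, and numbers $t_1,t_2$, as follows.

\smallskip
$\bullet$ If $e=0$, take $(\xi_i,\xi_j)$ for suitable $i\neq j$, and $(t_1,t_2)=(\frac12,\frac12)$.

\smallskip
$\bullet$ If $e=1$, then $Y$ is a divisor in the fibers, so the conormal polynomial $q$ cannot vanish at both $x_1$ and $x_2$. Take $(\xi_i,\theta_j)$ with $j\leqslant2$, and $(t_1,t_2)=(\frac12,\frac14)$. Here $\delta(Y)\geqslant2$ by Lemma~\ref{lem.hodge}.

\smallskip
$\bullet$ If $e=2$, then $x_1,x_2$ are general points. Take $(\theta_1,\theta_2)$ and $(t_1,t_2)=(\frac14,\frac14)$. Here $\delta(Y)\geqslant4$, since $Y$ is pulled back from $\bbP^m$ by Lemma~\ref{lem.geometry}(b).

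\smallskip
In each case $4t_1t_2\delta(Y)\geqslant1$. The map
\[ s\mapsto\sum\frac{z_1^{a_1}z_2^{a_2}}{a_1!\,a_2!}\,(\partial_2^{a_2}\partial_1^{a_1}s)|_Y \]
identifies the completion of $R$ at the prime of $Y$ with a power series ring in $z_1,z_2$.

The point $(t_1d,t_2d)$ lies in the joint Newton polyhedron of $s_1$ and $s_2$. Otherwise, for some positive weights $c_1,c_2$, both series would have weighted order greater than $d(t_1c_1+t_2c_2)$. Their intersection multiplicity would then exceed $4t_1t_2d^2\geqslant d^2/\delta(Y)$, contrary to B\'ezout's theorem.

So $(t_1d,t_2d)$ dominates a rational convex combination of vertices. Let $s'$ be the corresponding product of the coefficients at these vertices. By Lemma~\ref{lem.cut}(c), $Y$ is of type (A).

\medskip
{\bf Case II: $Y\subset\Delta$, and $Y$ is not a $Z_i$.}
If $\mult_Ys_1\leqslant d/(2m-4)$, then $Y$ is of type (B). Indeed, some word of length $\mult_Ys_1$ in the $\zeta_I$ takes $s_1$ to an element that is non-zero on $Y$, and Lemma~\ref{lem.cut}(b) applies.

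In the notation of~\eqref{e.norm}, choose a prime divisor $Y^*$ over $Y$, of bidegree $(d_1,d_2)$. The order $o$ of $s_1$ along $Y^*$ is at most $d/\max(d_1,d_2)$. The multiplicity bound holds for three kinds of divisors.

\smallskip
$\bullet$ If $Y^*=\{y_i^*=0\}$, then $Y$ is the discriminant divisor of $H_i$, of class $4(m-2)H$.

\smallskip
$\bullet$ If $Y^*$ is the discriminant of $f^*$, then $d_1=4(m-3)$.

\smallskip
$\bullet$ If $Y^*$ is the locus where $q$ divides $f^*$, then $d_2=m-2$. Moreover $\Delta$ has a cusp along $Y$, so $o\geqslant2\mult_Ys_1$.

\smallskip
In the remaining cases the general form on $Y$ has $m-1$ distinct roots, none of them a mark. If a field $\partial$ is tangent to $\Delta$ and transverse to $Y$, then $\partial^os_1$ is the first derivative that is non-zero on $Y$. If two fields $\xi_i,\xi_j$ are transverse, then $s'=\xi_i^os_1\cdot\xi_j^os_1$ shows that $Y$ is of type (A).

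Otherwise $Y$ is $G$-stable by Lemma~\ref{lem.geometry}(b), so $d_1$ is even. If $(d_1,d_2)=(0,1)$, the double root is a $\mathrm{PGL}_2$-equivariant function of a single mark, and hence equals that mark. This has been excluded, so $o\leqslant d/2$. If some $\xi_i$ is transverse, take $s'=\xi_i^os_1$.

If none is, then $Y$ is pulled back from $\bbP^m_\bbC$, and $x_1$ is a general point. As $z$ varies, the vectors $((w-z)^{-1})_w$ span all motions of the distinct roots. So $\theta_1$ is transverse, and we take $s'=\theta_1^os_1$. In both cases $Y$ is of type (A).

\medskip
{\bf Case III: $Y=Z_i$.}
Write $s_1\equiv f'(x_i)^es'\pmod{y_i}$ with $s'$ non-zero on $Y$. Put $\mu=e/d$ and $d'=\deg s'=d-2e\geqslant0$. If $i\notin I$, then $\zeta_I$ kills $y_i$ and takes $f'(x_i)$ to a non-zero scalar multiple of $y_I$. Let $t=\min_I\nu(y_I)$. For any sets $I_1,\dots,I_e$ not containing $i$, Lemma~\ref{lem.cut}(b) gives
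\begin{equation}\label{e.virtual}
\nu_Y(s'y_{I_1}\cdots y_{I_e})\geqslant U+et,\qquad U=d\eta-e(\beta_\zeta+t).
\end{equation}

Call $y_Iy_j^{m+1}$, with $i\notin I$ and $j\neq i$, a \emph{block}, and give it the weight $t+(m+1)\nu(y_j)$. On an irreducible subvariety of $Y$ of dimension $q$, at most $m-2-q$ of the $y_j$ with $j\neq i$ vanish. So some block is non-zero there, with $\nu(y_j)$ among the $m-1-q$ largest of these $2m$ values. Let $J$ be obtained by deleting $i$ and the index of the largest value, and put
\[ \tau=\frac t{2m+2}+\frac{\nu(y_J)}{4m-2}.\]
Run the recursion in the proof of Lemma~\ref{lem.cut}(a) with these blocks. It produces bases of $R_{Y,p}$ and of $(R_Y/s')_p$ whose members are products of blocks times elements of a fixed finite set. Their average weight is at least $p\tau-o(p)$.

Fix $0<x<x_0=1/(d'+2e(m+1))$. Filter $R_{Y,p}$ by the subspaces $(s')^jR_{Y,p-jd'}$ for $0\leqslant j\leqslant xp$, and use the above bases in the graded pieces. For large $p$, a basis element at level $j$ contains at least $je$ blocks. By~\eqref{e.virtual}, its value is at least $jU$ plus its weight, up to a bounded error. Therefore
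\[ h(Y)\geqslant(m-1)\tau+(U-d'\tau)\,\psi(x),\qquad \psi(x)=(m-1)\int_0^x(1-d'u)^{m-2}\,du .\]
Bernoulli's inequality gives $\psi(x_0)\geqslant\rho/(2e+\rho d')\geqslant\rho/d$. So we may let $\psi(x)$ tend to $\rho/d$. This yields
\[ h(Y)/\rho\geqslant\eta-\mu(\beta_\zeta+t)+(m+2\mu)\tau, \]
which is (C). \qed

\section{Proof of Lemma~\ref{lem.horizontal}}\label{sect.horizontal}

Suppose that $\eta>A-1$. Let $W$ be the center of $v$, let $c$ be its codimension, and let $b$ be as in Lemma~\ref{lem.drop}(b). If $c=2$, then $\mult_W\cM>d$, contrary to B\'ezout's theorem and $\delta(W)\geqslant1$. So $c\geqslant3$.

Call a root of the general form on $W$ \emph{special} if it is multiple or marked (equal to a mark). Let $m_j$ be the multiplicities of the special roots, and put $m'=m-\sum m_j$. Then
\begin{equation}\label{e.codim}
c=b+\sum_{\text{unmarked}}(m_j-1)+\sum_{\text{marked}}m_j .
\end{equation}

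\smallskip
{\bf Step 1: if $b\leqslant2$, then $m'\leqslant4$.}
Suppose that $b\leqslant2$ and $m'\geqslant5$. We work over $\overline K$. The $4d^2$-inequality~\cite[Chapter 2]{pukh-book} says that two general members of $\cM$ intersect with multiplicity greater than $4d^2$ along any non-canonical center of codimension at least $3$.

Prescribe, one at a time, all special roots of a general point of $W$. This gives a chain of smooth divisors, each of class $H$ or $2H$ in the previous one, which ends with some $X'\simeq X_{m',n'}$. The intersection $W\cap X'$ has codimension at most $b$ in $X'$. Choose a subvariety $W'$ of it of codimension $2$ in $X'$.

Some component $T$ of $\{s_1=s_2=0\}$ satisfies $\mult_{W'}T>4\delta(T)$. This inequality persists down the chain. If $T$ lies in the next divisor we keep it, and $\delta(T)$ does not increase. Otherwise we pass to a suitable component of the intersection. We end with such a $T\subset X'$ of codimension at most $2$. Codimension $1$ contradicts Lemma~\ref{lem.geometry}(c). In codimension $0$ or $2$ the multiplicity is $1$ and $\delta(T)\geqslant1$, again a contradiction.

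\medskip
{\bf Step 2.} Put $S=\int_v1_{k\geqslant2}\big((k-1)1_{r=0}+\frac k21_{r=1}\big)$. We show that
\begin{equation}\label{e.step2}
S+(b-1)_+<5,\quad\text{and every marked root has } m_j\leqslant7 .
\end{equation}
Let $\sigma$ be the least of the numbers $A$, $A-\beta(\xi_i)$ and $A-\frac12\beta(\theta_j)$. By~\eqref{e.A} and Lemma~\ref{lem.drop},
\begin{equation}\label{e.sigma}
\sigma\geqslant\tfrac12v(\Delta)+S+(b-1)_+,\qquad\sigma\geqslant c-1,\qquad \beta_\zeta\leqslant A .
\end{equation}
Hence, on a component of type (A) or (B),
\begin{equation}\label{e.third}
\nu_Y(s')/\deg s'\geqslant\tfrac12(\sigma-1).
\end{equation}

Suppose that~\eqref{e.step2} fails. We claim that every component $Y$ has $h(Y)\geqslant2+\frac14v(\Delta)$, which contradicts~\eqref{e.key}. Note that $v\geqslant0$ on $R$, so $h\geqslant0$ for all subvarieties.

For types (A) and (B), the claim follows from~\eqref{e.third} if $S+(b-1)_+\geqslant5$. If a marked root has multiplicity at least $8$, the first eight Taylor coefficients at that mark have $v\geqslant1$. Their common zero locus has dimension $m-8$. So $h\geqslant5/2$ in dimension $m-3$, and the claim follows again.

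For type (C), we have $h(Y)\geqslant\rho(A-1-\beta/2)$, where $\beta=\max(\beta_\zeta,0)$. In both situations $A-\frac12v(\Delta)+c\geqslant8$. Parts (a) and (c) of Lemma~\ref{lem.drop} therefore give
\[ A-\tfrac12\beta\geqslant\tfrac12v(\Delta),\qquad A-\tfrac12\beta\geqslant\tfrac12(A+c-1)\geqslant\tfrac14v(\Delta)+\tfrac72 .\]
Average these with weights $0.1$ and $0.9$. We get $h(Y)\geqslant\rho\,(0.275\,v(\Delta)+2.15)$, which suffices because $\rho\geqslant0.98$.

\medskip
{\bf Step 3.}
Let $E$ be the divisor of $v$ on a smooth model. After a finite extension of $K$, let $v'$ be the multiplicity along a component of the fiber of $E\to W$ over a general point $P$. Then $v'\geqslant v$ on $R$ and $v'(\Delta)=v(\Delta)$. The log discrepancy of $v'$ is $A+m-c$. Write $h'$ for its heights. By~\eqref{e.key}, some component $Y$ satisfies
\begin{equation}\label{e.vprime}
h'(Y)<2(m-c)+2+\tfrac14v(\Delta).
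\end{equation}
Hyperplanes through $P$ have $v'\geqslant1$, and tangent hyperplanes have $v'\geqslant2$. By Lemmas~\ref{lem.geometry}(a) and~\ref{lem.cut}(a), $h'\geqslant2q-\kappa$ in every dimension $q\geqslant\kappa$. With $q=m-2$, \eqref{e.vprime} and~\eqref{e.codim} give
\begin{equation}\label{e.step3}
v(\Delta)>8c-24-4\kappa=8b-24+\sum g_j .
\end{equation}
Here the contribution $g_j$ of a special root is at least $6m_j-8$ if it is unmarked, and at least $6m_j$ if it is marked. In particular $g_j\geqslant2m_j$ and $g_j\geqslant4$.

\medskip
{\bf Step 4.}
Since $c\geqslant3$, \eqref{e.step3} forces a multiple root to exist. Attach to each multiple root the number $m_j$ if it is unmarked and $2m_j-2$ if it is marked. Let $\lambda$ be the largest of these numbers. Then $v(\Delta)\leqslant\lambda S$.

Suppose that $b\leqslant2$. Then $\sum m_j\geqslant m-4$ by Step 1, and $\sum g_j<24+5\lambda$ by~\eqref{e.step2} and~\eqref{e.step3}. If $\lambda\leqslant12$, this gives $2m-8<84$, which is false. If $\lambda>12$, then $\lambda$ is the multiplicity of an unmarked root. So $\sum g_j\geqslant2m-16+4\lambda$, and $\lambda>2m-40>m$, which is also false.

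Thus $b\geqslant3$ and $S<3$, so that $\sum g_j<v(\Delta)<3\lambda$. A marked root, or an unmarked root with $m_j\geqslant3$, cannot realize $\lambda$, because its $g_j$ would be at least $3\lambda$. So $\lambda=2$, and the only special root is one unmarked double root. Now~\eqref{e.step3} gives
\[ b=3,\qquad c=4,\qquad\kappa=1,\qquad v(\Delta)=5,\qquad S=5/2 .\]
Then~\eqref{e.vprime} reads $h'(Y)<2m-19/4$, while~\eqref{e.sigma} gives $\sigma\geqslant7$. For types (A) and (B), \eqref{e.third} yields $h'(Y)\geqslant3+2(m-3)-1=2m-4$. If $Y=Z_i$, then $P\notin Y$. So $Y$ contains no curve of the base locus of the tangent hyperplanes, and again $h'(Y)\geqslant2m-4$. This contradiction proves the lemma. \qed

\section{Proof of Lemma~\ref{lem.vertical}}\label{sect.vertical}

Suppose that
\begin{equation}\label{e.false}
\eta>\cA+\cK=\sum\gamma_v(A-1)+(\tfrac m2-2)\ell .
\end{equation}

\smallskip
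{\bf Step 1: a reduction.}
If $A_0=1$, then $v|_K$ is the order along a prime divisor of the base of $\cX$. So at most two marks are congruent, and their difference has value $1$. If two marks are congruent, we call $v$ a \emph{simple collision}.

Call $v$ \emph{mild} if $A_0=1$ and no root is congruent to two marks. At the center of a mild place, $\cX$ is smooth over the base. We may assume that no mild place has a center of codimension $2$ contained in $\Delta$.

Indeed, let $F$ be the component of the fiber containing such a center. Either the fiber is smooth, or it consists of two copies of $X_{m,n-1}$ meeting along a hyperplane section. In the second case, the degrees of the movable part of $\cM$ on the two copies add up to $2d$. So its degree on $F$ is at most $2d$.

The center is the discriminant divisor of $F$, of class $4(m-1)H$. Hence the movable part has multiplicity less than $d$ along it. It follows that $v(\cM)-d(A-1)\leqslant\ord_F\cM$. Replacing $v$ by $\ord_F$ therefore preserves both the product formula and~\eqref{e.false}.

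After this reduction, \eqref{e.key} provides a component $Y$ with
\begin{equation}\label{e.goal}
h(Y)+2\cK-\tfrac14\nu(\Delta)<0 .
\end{equation}

\smallskip
{\bf Step 2: a local inequality.}
Let $\partial$ be $0$, some $\xi_i$, or $\theta_j$ with $j\leqslant2$. Define a number $\sigma_v$ and a function $r'$ on clusters by the following table.
\[
\begin{array}{c|c|c}
\partial&\sigma_v&r'\\ \hline
0&A&r\\
\xi_i&A-\beta_v(\xi_i)&r-1_i\\
\theta_j&A-\frac12\beta_v(\theta_j)+\int_v1_j1_{r\geqslant2}&r-1_j1_{r=1}
\end{array}
\]
By~\eqref{e.A} and Lemma~\ref{lem.drop}(a), $\sigma_v\geqslant\int_v\alpha(k,r')$. This also holds where $\beta_v$ was reset, since $\sigma_v=1$ there. Put
\begin{align*}
\chi&=\frac{r'(r'-1)}{16}+1_{r\geqslant3}\frac{k(k-5)}4-\frac{k(k-1)}4-\frac{7r(r-1)}{4m},\\
\Phi_v&=\tfrac12(\sigma_v-1)+2(A_0-1)+\int_v\chi .
\end{align*}
Then
\begin{equation}\label{e.global}
\tfrac12N(\partial)+\Lambda+2\cK-\tfrac14\nu(\Delta)\geqslant\sum\gamma_v\Phi_v+\varepsilon\ell ,
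\end{equation}
with $\varepsilon=1.2$ for $\partial=0$ or $\xi_i$, and $\varepsilon=0.1$ for $\partial=\theta_j$.

To see this, use~\eqref{e.clusters}, \eqref{e.light} and~\eqref{e.false}. The last term of $\chi$ integrates to $-7\ell$. For $\partial=0$, the terms $\frac12\eta$, $\Lambda$ and $2\cK$ use up $\ell$, $0.76\ell$ and $4\ell$. For $\xi_i$, we have
\[ \tfrac12(\tfrac m2-2)(\ell-\ell_i)\geqslant\tfrac1{16}\int r'(r'-1)-1.01\,\ell .\]
For $\theta_j$, the additional losses are $\frac14(m-4)\ell_j\leqslant\ell/8$ and
\[ \tfrac12\int1_j1_{r\geqslant2}\leqslant\tfrac12\sum_{l\neq j}(\ell_j+\ell_l)\leqslant\ell .\]

\smallskip
\emph{Claim. We have $\Phi_v\geqslant0$ unless $v$ is a simple collision. At a simple collision, $\Phi_v\geqslant-\frac7{2m}$ if $\partial=\xi_i$ and $x_i$ is one of the colliding marks, and $\Phi_v\geqslant\frac18-\frac7{2m}$ otherwise.}

\smallskip
Put $\varphi=\frac12\alpha(k,r')+2(r-1)_++\chi$, so that $\Phi_v\geqslant\int_v\varphi+2B_0-\frac52$. Its values are as follows.

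\smallskip
$\bullet$ For $r\leqslant1$, $\varphi=(k-1)/2\geqslant0$ if $r'=0$, and $\varphi=k/4$ if $r'=1$.

\smallskip
$\bullet$ For $r=2$, $\varphi=2+\frac k4-\frac7{2m}$ if $r'=1$, and $\varphi=\frac{21}8-\frac7{2m}$ if $r'=2$.

\smallskip
$\bullet$ For $3\leqslant r\leqslant m$, \eqref{e.a} gives
\[ \varphi=\frac{(2k-r'-3)^2+r'-17}{16}+(r-1)\Big(2-\frac{7r}{4m}\Big)\geqslant\frac52 .\]
Here the first term is at least $-1$. The second is concave in $r$ and exceeds $3.8$ at $r=3$ and at $r=m$.

\smallskip
If three marks are congruent, there is a cluster with $r\geqslant3$ at every level $t\leqslant1$, so $\Phi_v\geqslant0$. If not, and $A_0\geqslant2$, then $\Phi_v\geqslant1.9A_0-\frac52>0$. A simple collision with $r'=2$ has $\Phi_v\geqslant\frac18-\frac7{2m}$.

Next suppose that $\partial=\xi_i$, that $v$ is a simple collision of $x_i$ and $x_l$, and that some root is congruent to them. Then $\int_v\frac k41_l=\frac12\bar v(y_l)$. The number $\bar v(y_l)$ is a positive integer, because some other $y_j$ has $\bar v(y_j)=0$. Hence $\Phi_v\geqslant-\frac7{2m}$.

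In the remaining cases $v$ is mild and $\partial$ is regular at its center, of codimension $c$. It suffices to show that
\begin{equation}\label{e.mild}
2\sigma_v-v(\Delta)\geqslant2 .
\end{equation}
If $c=1$, then $\sigma_v=1$ and $v(\Delta)=0$. If $c\geqslant2$, then $\sigma_v\geqslant c-1$ by Lemma~\ref{lem.drop}(c), which settles the case $v(\Delta)=0$.

So let the reduction of $f$ have a root of multiplicity $k_0\geqslant2$. The left side of~\eqref{e.mild} is an integer, and it is at least $\int_v1_{k\geqslant2}k$. By Hensel's lemma and the Newton polygon, the $k_0$ roots stay in one cluster for $t\leqslant1/k_0$. So the integral is at least $1$, and we are done unless it equals $1$.

In that case $v(\Delta)=k_0-1$. Since $c\geqslant k_0$, the bound $\sigma_v\geqslant c-1$ gives~\eqref{e.mild} unless $c=k_0=2$. This was excluded in Step 1, and the claim is proved.

\medskip
{\bf Step 3.} We show that~\eqref{e.goal} fails for each type of $Y$.

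\smallskip
\emph{Type} (A). Lemmas~\ref{lem.cut}(a) and~\ref{lem.linear} give $h(Y)\geqslant\frac12N+\Lambda$; if $N<0$, apply Lemma~\ref{lem.linear} to $Y$ itself. Take the convex combination of the inequalities~\eqref{e.global} that corresponds to $N$.

At a simple collision of a pair other than $\{x_i,x_j\}$, the average of $\Phi_v$ is at least $\frac1{16}-\frac7{2m}>0$. The simple collisions of $x_i$ and $x_j$ have total weight at most $\ell_i+\ell_j\leqslant\ell$. They cost at most $\frac7{2m}\ell\leqslant0.1\,\ell$. This contradicts~\eqref{e.goal}.

\smallskip
\emph{Type} (B). In the same way, $h(Y)\geqslant\frac35(\eta-\mu\beta_\zeta)+\Lambda$. The integrand in~\eqref{e.calA} is at least $k/4$. So $\cA\geqslant0$, and $\beta_\zeta\leqslant4\cA+\frac m2\ell$ by Lemma~\ref{lem.drop}(a). As $\eta\geqslant\cA-2\ell$, we get
\[ \tfrac35(\eta-\mu\beta_\zeta)\geqslant\tfrac12\eta-\ell .\]
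Now~\eqref{e.global} for $\partial=0$ contradicts~\eqref{e.goal}.

\smallskip
\emph{Type} (C). For any $I$ with $|I|=m+1$ write $r_c=r_{I^c}$, and put
\[ T_I=\frac{k(r-r_c)}2+\frac{r_c(r_c-1)}4-\frac{r(r-1)}8,\qquad T'_I=T_I-(k-r_c)_+,\]
\[ T''=\frac{k(r-2)_+}2-\frac{r(r-1)}8 .\]
Use~\eqref{e.clusters}, writing $\ell_I=\ell-\ell_{I^c}$, and Lemma~\ref{lem.drop}(a). For the set $I'$ that realizes $\beta_\zeta$, we get
\[ \nu(y_I)\geqslant\int T_I,\qquad-\beta_\zeta\geqslant\int T'_{I'}-\sum\gamma_vB_X-\ell,\qquad\nu(y_J)\geqslant\int T'' .\]
By~\eqref{e.A}, $\cK\geqslant\int(r-2)_+-2\ell$. Combine these bounds with (C), \eqref{e.calA} and~\eqref{e.false}. The multiples of $\ell$ that are lost add up to at most $6.6\,\ell$. So the left side of~\eqref{e.goal} is at least $\rho\int\Psi$, where $a=a(k,r)$ and
\[ \Psi=a-1_{r=0}+\mu T'_{I'}+\mu_1T_I+\mu_2T''-\frac{k(k-1)}{4\rho}+3(r-2)_+-\frac{1.65\,r(r-1)}m .\]
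It remains to check that $\Psi\geqslant0$. We use
\[ \tfrac12-\tfrac1{2m}\leqslant\mu+\mu_1\leqslant\tfrac12,\qquad\tfrac14\leqslant\mu_2\leqslant0.254,\qquad\tfrac1{4\rho}\leqslant0.255 .\]

If $r\leqslant1$, then $a-1_{r=0}\geqslant k^2/2$, $T_I\geqslant0$, $T''=0$ and $T'_{I'}\geqslant-k$. So $\Psi\geqslant0.245\,k(k-1)$.

If $r=2$, then $a=\frac{k(k-1)}2+\frac14$. Also $T_I,T''\geqslant-\frac14$ and $T'_{I'}\geqslant-\frac14-(k-2)_+$. So
\[ \Psi\geqslant0.245\,k(k-1)-\tfrac12(k-2)_++0.06-3.3/m>0 .\]

If $3\leqslant r\leqslant m$, then $r_c(2k+1-r_c)\leqslant k(k+1)$ gives $T_I\geqslant\frac{k(k+1)}4-a$ for every $I$. Also $T'_{I'}\geqslant T_{I'}-k$ and $T''=\frac{k(k-1)}2-a$. Hence
\[ \Psi\geqslant0.246\,a-\frac k4-\frac{3k^2}{4m}+3(r-2)-\frac{1.65\,r^2}m .\]
Put $u=2k-r$. Then $a\geqslant u(u+1)/8$ and $k^2\leqslant(u^2+r^2)/2$, so
\[ \Psi\geqslant(0.026\,u^2-0.095\,u)+\Big(\frac{23}8r-6-\frac{2.03\,r^2}m\Big).\]
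The first bracket is at least $-0.1$. The second is concave in $r$ and exceeds $2$ at $r=3$ and at $r=m$. Thus $\Psi>0$.

All three types contradict~\eqref{e.goal}. Lemma~\ref{lem.vertical} is proved, and with it Theorem~\ref{thm.main}. \qed

\end{document}
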